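\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathscr C}
\newcommand\DD{\mathscr D}
\newcommand\EE{\mathscr E}
\newcommand\FF{\mathscr F}
\newcommand\MM{\mathscr M}
\newcommand\OO{\mathscr O}
\newcommand\RR{\mathscr R}
\newcommand\VV{\mathscr V}
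\newcommand\fm{\mathfrak m}
\newcommand\eps{\varepsilon}
\newcommand\red{\mathrm{red}}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\divi}{div}

\title[Boundedness of slc models]{On the boundedness of higher dimensional slc models in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Hacon and Kov\'acs \cite[Theorem 1]{HK} proved Alexeev's boundedness theorem for stable surfaces with a bound that does not depend on the base field. In this paper we extend their result to threefolds in all characteristics $p>5$, and to every dimension in large characteristic.

By an \emph{slc model} we mean a projective semi-log canonical pair $(X,B)$ of pure dimension, over an algebraically closed field, with $K_X+B$ ample. We call it an \emph{lc model} if $X$ is normal and irreducible. Here is our main result.

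\begin{Theorem}\label{t-main}
Given an integer $n\ge1$, a number $v>0$ and a DCC set $\CC\subset[0,1]\cap\Q$, there are positive integers $r$ and $p_0$ with the following property. If $(X,B)$ is an $n$-dimensional slc model over a field of characteristic $0$ or $p>p_0$, with $\coeff(B)\subseteq\CC$ and $(K_X+B)^n=v$, then $r(K_X+B)$ is very ample.

For $n=3$ one can take $p_0=5$, whatever $v$ and $\CC$ are.
\end{Theorem}

\begin{remark}
The case of surfaces is \cite{Ale94,HK}, and the case of characteristic zero is due to Hacon, McKernan and Xu \cite{HMX18}. Further results for surfaces are in \cite{Das,LR26}. For threefolds in positive characteristic there are boundedness theorems in the Fano setting \cite{Sat,Jia26}, and Seshadri constants of adjoint divisors are studied in \cite{Ros26}. To our knowledge, Theorem~\ref{t-main} is new in positive characteristic for every $n\geq3$.
\end{remark}

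\begin{remark}\label{r-inputs}
We use the existence of log canonical models over a single auxiliary field (Theorem~\ref{t-lcm}). For $n\le4$ this rests on published work. For $n\ge5$, Theorems~\ref{t-main} and \ref{t-dcc} and Corollary~\ref{c-lift} depend on the existence of good minimal models in characteristic zero, established in the recent preprints \cite{OAI26,HJL26}. These preprints are not needed if one considers only $\epsilon$-lc pairs for a fixed $\epsilon>0$, such as canonically polarized varieties with canonical singularities.

We do not obtain Theorem~\ref{t-main} for threefolds in characteristics $2$, $3$ and $5$. This restriction comes only from Theorems~\ref{t-lcm} and \ref{t-glue}, which we quote. Our constants are not effective.
\end{remark}

The heart of the paper is the next statement. Its proof uses no minimal model program, and for threefolds it covers every positive characteristic.

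\begin{Theorem}\label{t-sesh}
Given $n\geq 1$ and a DCC set $\CC\subset[0,1]\cap\Q$, there are $\delta>0$ and $p_0\geq1$ with the following property. If $(X,B)$ is an $n$-dimensional lc model over an uncountable field of characteristic $p>p_0$ and $\coeff(B)\subseteq\CC$, then the Seshadri constant of $K_X+B$ at a very general point is at least $\delta$. In particular $(K_X+B)^n\ge\delta^n$.

For $n\le3$ one can take $p_0=1$.
\end{Theorem}

We also extend \cite[Theorem 2]{HK}.

\begin{Theorem}\label{t-dcc}
Let $\CC\subset[0,1]\cap\Q$ be a DCC set. The volumes of the three dimensional slc models with coefficients in $\CC$, over all fields of characteristic different from $2,3,5$, form a DCC set.

For any $n$ and any $v\ge0$ there are $\delta>0$ and $p_0$ such that no $n$-dimensional slc model with coefficients in $\CC$, in characteristic $p>p_0$, has volume in $(v,v+\delta)$.
\end{Theorem}

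The proof of Theorem~\ref{t-main} has the following application.

\begin{Corollary}\label{c-lift}
Given $n$, $v$ and $\CC$ as in Theorem~\ref{t-main}, there is $p_1$ such that every slc model with these invariants, over a field $k$ of characteristic $p>p_1$, is the closed fiber of a flat projective family of slc models over the ring of Witt vectors of $k$.
\end{Corollary}

We prove Theorem~\ref{t-sesh} by contradiction. A sequence with Seshadri constants tending to zero gives rise to fibrations with birationally bounded fibers. This idea comes from \cite{EKL95,HwK03}. Inseparability obstructs the differentiation in the parameter direction used there. We use instead Hasse derivatives on $X$, whose poles are controlled by $K_X$, and we work on $X\times X$ in the manner of Faltings' product theorem \cite{Fal91}. We then extend sections from the generic fiber by iterating the trace of Frobenius. This combines P\u{a}un's tower \cite{Pau07} with ideas of \cite{MS14,Pat14,Eji23}, and it works even if the geometric generic fiber is not reduced. Finally we pass to the limit in a bounded family, following the strategy of \cite{HK} and \cite[\S5]{HMX13}.

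\section{Preliminaries}

\subsection{Definitions}
Our terminology for pairs is that of \cite{Kol13}. Varieties are integral. An \emph{snc pair} over a field $\kappa$ is a regular projective $\kappa$-variety with a boundary whose support has regular strata of the expected codimension. The field $\kappa$ may be imperfect. For $\Q$-divisors, $N\preceq N'$ means that $N'-N$ is $\Q$-linearly equivalent to an effective divisor.

Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field $k$, with function field $K$. We regard $H^0(N)=\{g\mid \divi g+N\ge0\}\cup\{0\}$ as a subspace of $K$. Products and powers of subspaces are taken in $K$. A nonzero rational $n$-form $\omega$ determines a canonical divisor on every normal model of $K$. We write $k_P$ for its coefficient along a prime divisor $P$ over $X$.

Suppose that $k$ has characteristic $p>0$, and let $q=p^e$. The trace of Frobenius sends $g\omega$ to $\phi(g)\omega$, where $\phi:K\to K$ is additive and $\phi(f^pg)=f\phi(g)$. For $N\in\Z$ and $b\in\{0,1\}$,
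\begin{equation}\label{e-trace}
\ord_Pg\ge-k_P-b-qN\quad\Longrightarrow\quad\ord_P\phi^e(g)\ge-k_P-b-N .
\end{equation}
The map $\phi:F_*\OO(K_W+D)\to\OO(K_W+D)$ is surjective when $W$ is smooth over $k$ and $D$ is reduced with simple normal crossings. By spreading out, the same holds for snc pairs with reduced boundary over a field $k\subseteq\kappa\subseteq K$. In a regular local ring of dimension $i$ we have
\begin{equation}\label{e-frob}
\fm^{(a+i-1)q}\subseteq(\fm^a)^{[q]}\qquad(a\geq1).
\end{equation}

If $k$ is uncountable and $L$ is an ample $\Q$-divisor, then $\eps(L)$ denotes the Seshadri constant $\inf_{C\ni x}L\cdot C/\mult_xC$ at a very general point $x$. For every $d$-dimensional subvariety $Y$ through such a point,
\begin{equation}\label{e-sesh}
L^d\cdot Y\ge\eps(L)^d\mult_xY .
\end{equation}
If $t$ is smaller than the Seshadri constant of $L$ at a smooth point, then $lL$ separates $\lceil lt\rceil$-jets there for all large and divisible $l$. See \cite[\S5.1]{Laz04} and \cite{MS14}.

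\subsection{Ultraproducts}
Fix a non-principal ultrafilter on $\mathbb N$. The words ``almost all $m$'' and the symbol $\lim$ refer to it. For sequences of real numbers, $a\lesssim b$ means that there is a constant $C$ with $a_m\le Cb_m$ for almost all $m$. We often omit the index $m$.

Let $\kappa_m$ be function fields of a fixed transcendence degree $i\ge0$ over algebraically closed fields, and let $\kappa^*$ be their ultraproduct. Any finite collection of schemes of finite type, morphisms and divisors over $\kappa^*$ is defined over a finitely generated subring $R\subset\kappa^*$. Choosing representatives for generators of $R$ gives homomorphisms $R\to\kappa_m$ for almost all $m$. Thus an object $Y$ over $\kappa^*$ has \emph{specializations} $Y_m$.

A nonzero element of $R$ has nonzero image for almost all $m$. Hence a constructible property holds for $Y$ if and only if it holds for almost all $Y_m$. In particular geometric normality, ampleness, linear equivalences and intersection numbers pass to almost all specializations. We need three more facts.
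\begin{enumerate}
\item If $Y$ is integral, then so is $Y_m$ for almost all $m$ \cite[\S2]{vdDS}.
\item Reduced equidimensional subschemes of $\PP^N_{\kappa_m}$ of bounded degree are, for almost all $m$, the specializations of one reduced subscheme of $\PP^N_{\kappa^*}$. It is integral if they are. See \cite[\S1.2]{HK} and \cite[2.10]{vdDS}.
\item If $Y$ is regular, then so is $Y_m$ for almost all $m$. If $\kappa^*$ has characteristic zero, this holds because $Y$ is smooth. In characteristic $p$, the $\kappa_m$ have $p$-bases with $i$ elements, which define a $p$-basis of $\kappa^*$, and the dual derivations correspond. Now apply Zariski's Jacobian criterion \cite[Theorem 30.5]{Mat86}.
\end{enumerate}
So snc pairs specialize to snc pairs with the same strata.

Let $(W_0,D_0)$ be an snc pair with $D_0$ reduced. The log discrepancy of a prime divisor $P$ over $W_0$ is a nonnegative integer. It is zero exactly when $P$ is \emph{toroidal}, that is, given by a monomial valuation at the generic point of a stratum. Toroidal divisors are indexed by a stratum and a primitive vector of positive weights. We may therefore identify those over $W_0$ with those over $W_{0,m}$.

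The next lemma is a variant of the reduction in \cite[5.7]{HMX13}.

\begin{lemma}\label{l-dickson}
Let $(W_0,D_0)$ be an snc pair over $\kappa^*$ with $D_0$ reduced. Let $b_m$ be a function from the prime divisors over $W_{0,m}$ to a fixed DCC subset of $[0,1]$. For toroidal $P$ put $b(P)=\lim b_m(P)$.

There is a sequence of blow ups of strata $W\to W_0$ with the following properties, where $D=\sum D_j$ is the reduced preimage of $D_0$ and $\Phi=\sum b(D_j)D_j$.
\begin{enumerate}
\item For almost all $m$ we have $b_m(D_j)\le b(D_j)$ for all $j$.
\item Fix $0\le t<1$. For almost all $m$, every Cartier divisor $H$ on $W_{0,m}$, every $l\ge1$ and every nonzero $u\in H^0(W_m,l(K_W+t\Phi)+H)$, we have
\[
\ord_Pu+l(k_P+b_m(P))+\mult_PH\ge0
\]
for all prime divisors $P$ over $W_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for any $W$, because elements of a DCC set cannot approach a limit strictly from above.

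For toroidal divisors with the same center, write $P'\le P$ if every weight of $P'$ is at most the corresponding weight of $P$ and $b(P')\le b(P)$. The values of $b$ lie in the closure of a DCC set, which is again a DCC set. By Dickson's lemma there are finitely many toroidal divisors $P'$ such that every toroidal $P$ satisfies $P'\le P$ for one of them. Choose $W$ so that they all appear on it.

Given $u$ as in (2), consider the divisor
\[
E=\tfrac1l(\divi u+H)+K_{W_0}+D_0\ \ge\ (1-t)D_0
\]
on $W_{0,m}$. If $a_P$ is the log discrepancy of $P$ for $(W_0,D_0)$, we must show that
\[
\mult_PE+a_P\ge1-b_m(P).
\]
This is clear if $a_P\ge1$ or if $\mult_PD_0\ge1/(1-t)$. Only finitely many divisors $P$ remain, and they are toroidal. For each of them we have $tb(P)\le b_m(P)$ for almost all $m$. Choosing $P'\le P$ on $W$, we get
\[
\mult_PE\ge\mult_{P'}E\ge1-tb(P')\ge1-tb(P)\ge1-b_m(P).\qedhere
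\]
\end{proof}

\subsection{Log canonical models and gluing}
The following two results are not used in the proof of Theorem~\ref{t-sesh}.

\begin{theorem}\label{t-lcm}
Let $(W,\Phi)$ be an $n$-dimensional snc pair over an algebraically closed field, where $\Phi$ is an $\R$-boundary and $K_W+\Phi$ is big. Assume that the characteristic is zero, or that $n=3$ and the characteristic is greater than $5$. Then there is a birational contraction $W\dashrightarrow Y$ such that $(Y,\Phi_Y)$ is log canonical, $K_Y+\Phi_Y$ is ample, and on a common model $W\xleftarrow{\rho}W'\xrightarrow{\psi}Y$ we have
\[
\rho^*(K_W+\Phi)=\psi^*(K_Y+\Phi_Y)+E
\]
with $E$ effective and $\psi$-exceptional.
\end{theorem}

\begin{proof}
In positive characteristic this is \cite[Corollary 1.8]{Wal18}. In characteristic zero it is \cite{BCHM} if $\lfloor\Phi\rfloor=0$. For $n\le4$ it follows from \cite{Bir10,Fuj10}, using \cite[3.2]{Bir11} to pass to real coefficients. The remaining cases are in \cite{OAI26,HJL26}.
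\end{proof}

In characteristic different from $2$, the normalization of a demi-normal scheme $X$ carries a conductor $\bar D\subset\bar X$ and an involution $\tau$ of the normalization $\bar D^\nu$. The triple $(\bar X,\bar D,\tau)$ determines $X$ \cite[5.3]{Kol13}.

\begin{theorem}[{\cite[5.13]{Kol13}, \cite{Pos}}]\label{t-glue}
Work over an algebraically closed field, either in characteristic zero, or in dimension three and characteristic greater than $5$. Normalization gives a bijection between slc models $(X,B)$ and disjoint unions of lc models $(\bar X,\bar D+\bar B)$ equipped with a generically fixed point free involution of $(\bar D^\nu,\operatorname{Diff}_{\bar D^\nu}\bar B)$.
\end{theorem}

\subsection{Heights and birational boundedness}\label{s-heights}
From now on we fix $n$ and $\CC$. We may assume that $0,1\in\CC$. Unless we say otherwise, $(X,B)$ is an $n$-dimensional lc model with coefficients in $\CC$, over an uncountable algebraically closed field $k$ of characteristic $p>0$. We put $K=k(X)$ and $L=K_X+B$, and we also write $L$ for its pull-backs.

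A nonzero finite dimensional $k$-subspace $V\subset K$ defines a divisor
\[
N_V=-\sum_P\min_{g\in V}\ord_P(g)\,P
\]
on each normal model of $K$. It is Cartier and base point free on all sufficiently high models. Define the \emph{height} of a divisor $N$ on $X$, and that of $V$, by
\[
h(N)=\frac{N\cdot L^{n-1}}{L^n},\qquad h(V)=h(N_V).
\]
Then $h(VV')=h(V)+h(V')$, and $h(V)\le h(N)$ if $V\subseteq H^0(N)$. Siu's inequality \cite[2.2.15]{Laz04}, whose proof is valid in any characteristic, gives
\begin{equation}\label{e-siu}
N_V\preceq tL\qquad\text{for all rational }t>nh(V)
\end{equation}
on a high model. This relation can be pushed forward, pulled back by a dominant morphism, or restricted to a generic fiber. In the last two cases it shows that an intersection number of nef divisors does not decrease when a factor $N_V$ is replaced by $nh(V)L$.

\begin{lemma}\label{l-coord}
There is a constant $c\geq1$, depending only on $n$ and $\CC$, with the following property. Let $0<\eps\le\min\{1,\eps(L)\}$. Then $K=k(z_1,\dots,z_{n+1})$ for some functions such that $\omega=dz_1\wedge\dots\wedge dz_n\ne0$ and $V=\langle1,z_1,\dots,z_{n+1}\rangle$ satisfies
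\[
h(V)\le c/\eps,\qquad h(B_\red)\le c/\eps .
\]
Moreover, take $K_X=\divi\omega$ and let $\partial^\alpha$ be the Hasse derivatives with respect to $z_1,\dots,z_n$. There are a rational number $\gamma\le c/\eps$ and an effective integral divisor $G\preceq\gamma L$ such that $\Supp L\subseteq\Supp G$, the functions $z_1,\dots,z_n$ are \'etale coordinates on the smooth locus of $X\setminus G$, and
\[
\partial^\alpha H^0(lL)\subseteq H^0(lL+|\alpha|G)\qquad\text{for all }l,\alpha .
\]
\end{lemma}

\begin{proof}
Suppose that $h(K_X)<0$. Apply bend and break \cite[II.5.8]{Kol96} to a general complete intersection curve for a multiple of $L$. It gives a curve of $L$-degree at most $2n/(-h(K_X))$ through a very general point. So in all cases $-h(K_X)\le2n/\eps$, and $h(B)\le1+2n/\eps$. This bounds $h(B_\red)$, as the positive elements of $\CC$ are bounded away from zero.

Choose an integer $t$ with $2n+2<t\eps\le2n+3$ and put $N=tK_X+\lceil tB\rceil$. Let $x\ne y$ be any two smooth points outside $B$ at which the Seshadri constant is $\eps(L)$. On their blow up, $tL-t'(E_x+E_y)$ is ample for some rational $t'>n+1$. Write
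\[
K_X+qN\ge(K_X+jN)+(q-j)tL,
\]
with $j$ bounded and $q-j$ sufficiently divisible. Serre vanishing shows that $H^0(K_X+qN)$ surjects onto $\OO_X/(\fm_x\fm_y)^{(n+1)q}$ for $q\gg0$. Applying $\phi^e$ and \eqref{e-frob}, as in \cite{MS14}, we find that $H^0(K_X+N)$ surjects onto $\OO_X/(\fm_x\fm_y)^2$. Hence $|K_X+N|$ is birational. Divide its sections by a fixed nonzero one. In the resulting space choose a separating transcendence basis $z_1,\dots,z_n$ and a primitive element $z_{n+1}$. Then $h(V)\le1+t+h(B_\red)$.

Now let $K_X=\divi\omega$ and $H=N_V$. Since $\omega$ is pulled back from $\PP^n$, on every normal model we have
\begin{equation}\label{e-ram}
R:=\divi\omega+(n+1)H\ge0 .
\end{equation}
On $X$ put $G=(2n+4)(R+H+B_\red)$. Since $R+B=L+(n+1)H$, the bound on $G$ follows from \eqref{e-siu}. The assertions about $\Supp L$ and about \'etale coordinates are clear.

It remains to bound the poles of $\partial^\alpha g$ along a component $P$ of $G$. Take \'etale coordinates $u_1,\dots,u_n$ at the generic point of $P$, with $u_1$ a uniformizer. Let
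\[
T:K\to K[[\xi_1,\dots,\xi_n]],\qquad T(g)=\sum\partial^\alpha(g)\xi^\alpha,
\]
be the Taylor homomorphism, and put $\zeta_j=T(u_j)-u_j$. Then $T(g)=\sum\partial_u^\beta(g)\zeta^\beta$, and $\ord_P\partial_u^\beta g\ge\ord_Pg-|\beta|$. Apply this to $z_1,\dots,z_n$ and invert the Jacobian matrix $J$, whose determinant has order $k_P$. We get
\[
\zeta=J^{-1}\xi+\sum_{|\beta|\ge2}c_\beta\zeta^\beta,\qquad\ord_PJ^{-1}\ge-a,\quad\ord_Pc_\beta\ge-a-|\beta|,
\]
where $a=\mult_PR+n$. After the substitution $\zeta=u_1^{a+2}\zeta'$, $\xi=u_1^{2a+2}\xi'$, all coefficients of this equation lie in $\OO_{X,P}$. So $\zeta'_j\in\OO_{X,P}[[\xi']]$. It follows that
\[
\ord_P\partial^\alpha g\ge\ord_Pg-(2a+2)|\alpha|,
\]
and $2a+2\le\mult_PG$.
\end{proof}

We keep $z_j$, $V$ and $\omega$ as in the lemma. For a field $k\subseteq\kappa\subseteq K$, let $X_\kappa$ denote the generic fiber of a sufficiently high model of $X$ over a model of $\kappa$. Call a prime divisor over $X$ \emph{special} if it is exceptional over $X$ or a component of $B$.

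\begin{lemma}\label{l-special}
Let $K/\kappa$ have transcendence degree $d\ge1$, and let $w_1,\dots,w_{n-d}$ be a transcendence basis of $\kappa/k$. Put $V'=V\cdot\langle1,w_1,\dots,w_{n-d}\rangle$, and let $\theta\geq\max\{1,h(V'),h(B_\red)\}$. Let $W^\circ\subset\PP^{n+1}_\kappa$ be the closure of the $K$-point $(1:z_1:\dots:z_{n+1})$. Let $\Sigma^\circ$ be the union of those prime divisors of $W^\circ$ that are centers of special divisors. Then
\[
\deg W^\circ,\ \deg\Sigma^\circ\ \le\ (n+3)(n\theta)^d\,L^d\cdot X_\kappa .
\]
\end{lemma}

\begin{proof}
Let $X'$ be the normalization of the image of the birational map given by $V'$. The divisor $H'=N_{V'}$ is ample and free on $X'$. Let $\Sigma$ be the sum of the special prime divisors of $X'$. Define a coherent subsheaf $\FF\subseteq\OO(K_{X'}+\Sigma)$ by imposing
\[
\ord_Pg\ge-k_P-\mult_PB_\red
\]
for each of the finitely many prime divisors $P\subset X$ that are exceptional over $X'$. By \eqref{e-trace} we have $\phi^e(F^e_*\FF)\subseteq\FF$. At the generic points of $\Sigma$, both sheaves equal $\OO(K_{X'}+\Sigma)$.

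By Serre vanishing and Castelnuovo--Mumford regularity, $(F^e_*\FF)\otimes\OO((n+1)H')$ is globally generated for $e\gg0$ (cf.\ \cite{Kee08}). So $\FF\otimes\OO((n+1)H')$ has a section $g$ that generates it at the generic points of $\Sigma$. By \eqref{e-ram}, the function $g$ has a pole along every component of $\Sigma$, and
\[
1,g\in H^0\bigl(X,K_X+B_\red+(n+1)N_{V'}\bigr).
\]
Thus $h(\langle1,g\rangle)\le(n+3)\theta$.

Let $P$ be a special divisor, trivial on $\kappa$ as a valuation, whose center on $W^\circ$ has dimension $d-1$. The residues at $P$ of the $w_j$ and of the ratios of elements of $V$ generate a field of transcendence degree $n-1$ over $k$. So $P$ is a component of $\Sigma$, and hence a pole of $g$. Therefore
\[
\deg\Sigma^\circ\le N_{\langle1,g\rangle}\cdot N_V^{d-1}\cdot X_\kappa,\qquad\deg W^\circ=N_V^d\cdot X_\kappa .
\]
We conclude by \eqref{e-siu}.
\end{proof}

\begin{corollary}\label{c-model}
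Consider a sequence of data $(X_m,B_m,\kappa_m,\dots)$ as in Lemma~\ref{l-special}, with $d$ fixed and $\theta^dL^d\cdot X_\kappa\lesssim1$. Assume that $n\le3$ or that $\kappa^*$ has characteristic zero. Then there are an snc pair $(W,D)$ over $\kappa^*$ with $D=\sum D_j$ reduced, an $\R$-divisor $0\le\Phi\le D$, and a big and free divisor $H$ on $W$, with the following properties.
\begin{enumerate}
\item For almost all $m$, the variety $W_m$ is a model of $K_m/\kappa_m$, and $V_m$ generates $\OO(H_m)$.
\item Let $L_W$ be the push-forward to $W_m$ of $L_m|_{X_\kappa}$. For almost all $m$,
\[
L_W=K_W+\sum\beta_{j,m}D_j\le K_W+\Phi
\]
for some rational numbers $\beta_{j,m}$.
\item Fix $0\leq t<1$. For almost all $m$, all $l\ge1$, $l'\ge0$ and all nonzero $u\in H^0(W_m,l(K_W+t\Phi)+l'H)$, we have
\[
\ord_Pu\ge-\mult_P(lL+l'N_V)
\]
for every prime divisor $P\subset X_m$ whose valuation is trivial on $\kappa_m$.
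\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{l-special}, the pairs $(W^\circ_m,\Sigma^\circ_m)$ are specializations of a pair $(W^\circ,\Sigma^\circ)$ over $\kappa^*$. This pair has a projective log resolution $W_0$, by Hironaka's theorem or by \cite{Lip78,CP}. Choose it so that a reduced snc divisor $D_0$ contains the preimage of $\Sigma^\circ$, and $W_0\setminus D_0$ maps isomorphically onto an open subset of $W^\circ$. Then $D_{0,m}$ contains all special prime divisors of $W_{0,m}$.

Let $H$ be the pull-back of the hyperplane at infinity. Apply Lemma~\ref{l-dickson} with $b_m(P)=\mult_PB_m$ if $P$ is a divisor on $X_m$, and $b_m(P)=1$ otherwise. Since $(X_m,B_m)$ is log canonical, $\beta_{j,m}\le b_m(D_j)$. Now (2) and (3) follow from the two parts of that lemma.
\end{proof}

\begin{remark}\label{r-elc}
If all the pairs $(X_m,B_m)$ are $\epsilon$-lc, we may take $b_m(P)=1-\epsilon$ for exceptional $P$. Then $\lfloor\Phi\rfloor=0$.
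\end{remark}

\section{The proofs of the main results}

\subsection{A fibration with bounded fibers}
Let $\kappa=k(S)$. We say that a finite dimensional $k$-subspace $\Lambda\subset\kappa$ \emph{separates $a$-jets} if it surjects onto $\OO_{S,s}/\fm_s^{a+1}$ for a general closed point $s\in S$. It is enough to check this at one smooth point where $\Lambda$ is regular.

\begin{proposition}\label{p-fib}
Let $(X_m,B_m)$ be a sequence of lc models as in \S\ref{s-heights}, with $\eps=\eps(L_m)\le1$. Then there is an integer $1\le d\le n$ and, for almost all $m$, a subfield $\kappa\subset K$ containing $k$ with the following properties.
\begin{enumerate}
\item $\kappa$ is algebraically closed in $K$, and $K/\kappa$ has transcendence degree $d$.
\item $\kappa$ has a transcendence basis $w$ with $h(\langle1,w\rangle)\lesssim1/\eps$.
\item $L^d\cdot X_\kappa\lesssim\eps^d$.
\item Fix $\eta>0$. For almost all $m$ there are $a\ge1$ and $\Lambda\subset\kappa$ such that $\Lambda$ separates $a$-jets and $h(\Lambda)\le\eta a/\eps$.
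\end{enumerate}
\end{proposition}

\begin{proof}
We use $V$, $G$, $\gamma$ and $c$ from Lemma~\ref{l-coord}. On $X\times X$ let $\Delta$ be the diagonal, $L_j=p_j^*L$ and $M=L_1+L_2$. For $t>0$ put
\[
\DD_t=\{0\le D\sim_\Q M\mid\mult_\Delta D\ge t\},\qquad Z(t)=\bigcap_{D\in\DD_t}\Supp D .
\]
If $\DD_t$ is empty, then $Z(t)=X\times X$. The closed sets $Z(t)$ contain $\Delta$ and increase with $t$.

Through a very general point $x$ there is a curve $C$ with $L\cdot C<2\eps\mult_xC$. Every member of $\DD_{2\eps}$ contains $\{x\}\times C$. So some component of $Z(2\eps)$ strictly contains $\Delta$.

For an integer $A\ge2$, consider the largest dimension of a component of $Z(A\eps)$ containing $\Delta$. For almost all $m$ it has the same value $n+d(A)$. Let $d=d(A_0)$ be the maximum of the numbers $d(A)$, so that $1\le d\le n$. Choose a component $Z\supset\Delta$ of $Z(A_0\eps)$ of dimension $n+d$. For each $A\ge A_0$, the variety $Z$ is a component of $Z(A\eps)$ for almost all $m$.

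\begin{claim}\label{c-gap}
Every $D\in\DD_{A\eps}$ satisfies
\[
\mult_ZD\ge\mu_A:=\frac{A-A_0}{1+cA_0}\,\eps .
\]
\end{claim}

\begin{proof}
Let $lD$ be the divisor of $s\in H^0(lL)\otimes H^0(lL)$, and let $\mu=\mult_ZD$. Some derivative $s'=(\partial^\alpha\otimes\partial^\beta)s$ of total order $l\mu$ does not vanish on $Z$. It lies in $H^0(lL+l\mu G)^{\otimes2}$, and it has multiplicity at least $l(A\eps-\mu)$ along $\Delta$.

Take $G'\ge0$ with $G+G'\sim_\Q\gamma L$. Add $l\mu(p_1^*G'+p_2^*G')$ to the divisor of the section $s'$, and divide by $l(1+\gamma\mu)$. The result is effective and $\Q$-linearly equivalent to $M$. It does not contain $Z$, because $Z$ dominates both factors. So it is not in $\DD_{A_0\eps}$, and
\[
A\eps-\mu<(1+\gamma\mu)A_0\eps\le A_0\eps+cA_0\mu .\qedhere
\]
\end{proof}

\begin{claim}\label{c-deg}
We have $M^{n+d}\cdot Z\lesssim\eps^dL^n$. Hence $L_1^a\cdot L_2^b\cdot Z\lesssim\eps^dL^n$ whenever $a+b=n+d$.
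\end{claim}

\begin{proof}
Put $t=2A_0\eps$. For sufficiently divisible $l$, let $I_l\subseteq H^0(lM)$ consist of the sections of multiplicity at least $lt$ along $\Delta$. It is defined by the vanishing of
\[
(\partial^\alpha\otimes1)s|_\Delta\in H^0(2lL+|\alpha|G)\qquad\text{for }|\alpha|<lt .
\]
Counting these conditions gives
\begin{equation}\label{e-count}
M^{2n}-\vol(I_\bullet)\le\binom{2n}{n}t^n(2+\gamma t)^nL^n\lesssim\eps^nL^n .
\end{equation}
If $d=n$, then $I_l=0$ and we are done.

Suppose that $i=n-d>0$. Then $\DD_{2t}\ne\emptyset$ for almost all $m$, so $I_\bullet$ contains an ample series. On the normalized blow up of the base ideal $\mathfrak a$ of $I_l$, write $M=P+E$, where $lP$ is the moving part and $\mathfrak a\OO=\OO(-lE)$. Fujita approximation for graded linear series \cite[Theorem 3.5]{LM09} says that $P^{2n}\to\vol(I_\bullet)$ as $l\to\infty$.

For sufficiently divisible $l$, the variety $Z$ is a component of the zero locus of $\mathfrak a$. By Claim~\ref{c-gap}, the Samuel multiplicity $e_Z(\mathfrak a)$ along $Z$ is at least $(l\mu_{2A_0})^i$. Since $M$ and $P$ are nef,
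\[
M^{2n}-P^{2n}=\sum_jM^j\cdot P^{2n-1-j}\cdot E\ \ge\ M^{n+d}\cdot P^{i-1}\cdot E\ \ge\ \frac{e_Z(\mathfrak a)}{l^i}\,M^{n+d}\cdot Z .
\]
For the last inequality, keep only the components of $E$ that dominate $Z$. As $\eps\lesssim\mu_{2A_0}$, the claim follows from \eqref{e-count}.
\end{proof}

Let $Z_x\subseteq X$ be the reduced fiber of $p_1:Z\to X$. For general $x$ it has pure dimension $d$ and contains $x$. By Claim~\ref{c-deg}, there is a constant $C_0$ such that
\begin{equation}\label{e-fibdeg}
L^d\cdot Z_x\le C_0\eps^d .
\end{equation}

\begin{claim}\label{c-equiv}
The fiber $Z_x$ is irreducible for general $x$, and $Z_x=Z_y$ for very general $(x,y)\in Z$.
\end{claim}

\begin{proof}
Choose $A$ with $\mu_A>C_0\eps$. A very general $(x,y)\in Z$ lies on no other component of $Z(A\eps)$, and $y$ lies on exactly one component $Y'$ of $Z_x$.

Let $Y$ be any component of $Z_y$ through $y$. If some $D\in\DD_{A\eps}$ did not contain $\{x\}\times Y$, it would cut out on $Y$ a cycle of multiplicity at least $\mu_A$ at $y$. Then \eqref{e-sesh} would give $L^d\cdot Y\ge\mu_A\eps^{d-1}$, contradicting \eqref{e-fibdeg}. Hence $\{x\}\times Y$ lies in $Z(A\eps)$, and therefore in $Z$. So $Y=Y'$.

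In particular, only one component of $Z_y$ passes through $y$. On the other hand, the components of the geometric generic fiber of $Z\to X$ are Galois conjugate, so they all contain the rational point given by $\Delta$. Thus there is only one component, and $Z_y=Y=Y'=Z_x$.
\end{proof}

Define
\[
\kappa=\{g\in K\mid p_1^*g=p_2^*g\text{ on }Z\}.
\]
A function $g\in K$ algebraic over $\kappa$ is constant on a general $Z_x$, with value $g(x)$. So $\kappa$ is algebraically closed in $K$. The field $k(Z)$ is a compositum of two copies of $K$ over $\kappa$, so $K/\kappa$ has transcendence degree at least $d$.

Renumber the $z_j$ temporarily so that $p_2^*z_1,\dots,p_2^*z_d$ is a transcendence basis of $k(Z)$ over $p_1^*K$. For $j>d$, let $Q_j\in K[T_1,\dots,T_d,T_j]$ be the irreducible relation over $p_1^*K$ between these functions and $p_2^*z_j$. Normalize it so that one coefficient is $1$.

For general $x$, the zero set of $Q_j(x;T)$ is the closure of the image of $Z_x$, so it is irreducible. Since the degree and the normalization of $Q_j(x;T)$ are fixed, this polynomial is determined by $Z_x$. By Claim~\ref{c-equiv}, the coefficients of $Q_j$ lie in $\kappa$. Hence $Q_j(z_1,\dots,z_d,z_j)=0$ in $K$. This proves (1). It also shows that the coefficients of the $Q_j$ include a transcendence basis $w$ of $\kappa$.

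Let $V_j$ be the $k$-span of the coefficients of $Q_j$. The prime divisor $\Gamma_j\subset X\times\PP^{d+1}$ defined by $Q_j$ is the image of $Z$ under a generically finite rational map. If $\xi$ is the hyperplane class, then $\Gamma_j\sim N_{V_j}+(\deg Q_j)\xi$. By \eqref{e-siu} and Claim~\ref{c-deg},
\begin{align*}
(\deg Q_j)L^n&=\Gamma_j\cdot L^n\cdot\xi^d\le(nh(V))^d\,L_1^n\cdot L_2^d\cdot Z\lesssim L^n,\\
h(V_j)L^n&=\Gamma_j\cdot L^{n-1}\cdot\xi^{d+1}\le(nh(V))^{d+1}L_1^{n-1}\cdot L_2^{d+1}\cdot Z\lesssim L^n/\eps .
\end{align*}
The second line proves (2).

The variety $W^\circ$ of Lemma~\ref{l-special} is an irreducible component of the intersection of the hypersurfaces $Q_j=0$. By the first line and B\'ezout's theorem, $\deg W^\circ\lesssim1$. The geometric generic fiber over $\kappa$ is irreducible, and its multiplicity $\varrho$ is at most $\deg W^\circ$. So $\varrho\lesssim1$. The support of the fiber through a general point $x$ is $Z_x$. Thus $L^d\cdot X_\kappa=\varrho\,L^d\cdot Z_x$, and (3) follows from \eqref{e-fibdeg}.

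It remains to prove (4). If $d=n$, then $\kappa=k$ and we take $\Lambda=k$. Suppose that $d<n$. Choose a normal projective model $S$ of $\kappa$ such that the closure $Y\subset X\times S$ of the graph of $X\dashrightarrow S$ is flat over $S$. Let $\lambda$ be the Deligne pairing of $d+1$ copies of $L$ on $Y/S$ \cite[Appendix A]{BE21}. It is a $\Q$-line bundle on $S$ that commutes with base change and represents the push-forward of $L^{d+1}$. In particular it is nef. The scheme $Y\times_SY$ is irreducible of multiplicity at most $\varrho$, and its reduction is birational to $Z$. Therefore
\begin{equation}\label{e-lambda}
\lambda\cdot L^{n-1}\cdot Y\le\varrho\,L_1^{n-1}\cdot L_2^{d+1}\cdot Z\lesssim\eps^dL^n .
\end{equation}

\begin{claim}\label{c-base}
Fix $A>A_0$. For almost all $m$, every curve $T\subseteq S$ through a very general point $s$ satisfies $\lambda\cdot T\ge\mu_A\eps^d\mult_sT$.
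\end{claim}

\begin{proof}
Let $s$ be the image of a very general $(x,y)\in Z$. Let $\widetilde T$ be the normalization of $T$, and put $\widetilde Y=Y\times_S\widetilde T$. By flatness, the image $Y'\subseteq X$ of any component of $\widetilde Y$ contains $Z_x$ and has dimension $d+1$. So $\{x\}\times Y'$ passes through $(x,y)$ and is not contained in $Z$. Hence it is not contained in $Z(A\eps)$.

We can therefore choose $D\in\DD_{A\eps}$ whose restriction $D_x\sim_\Q L$ to $\{x\}\times X$ contains none of the varieties $Y'$. By Claim~\ref{c-gap}, it has multiplicity at least $\mu_A$ along $Z_x$.

Let $(\OO,\fm)$ be the local ring of $X$ at the generic point of $Z_x$. Since $\OO/\fm_s\OO$ has length $\varrho$, we have $\fm^\varrho\subseteq\fm_s\OO$. So a local equation of $lD_x$ lies in $\fm_s^{\lfloor l\mu_A/\varrho\rfloor}\OO$. The ideal $\fm_s$ defines a divisor of degree $\mult_sT$ on $\widetilde T$. Letting $l\to\infty$, we obtain
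\[
\lambda\cdot T=L^d\cdot D_x\cdot\widetilde Y\ge\frac{\mu_A}{\varrho}\,\mult_sT\cdot\varrho\,(L^d\cdot Z_x).
\]
Finally $L^d\cdot Z_x\ge\eps^d$ by \eqref{e-sesh}.
\end{proof}

Add a small ample $\Q$-divisor to $\lambda$, so that it becomes ample and \eqref{e-lambda} still holds. For large and divisible $l$, the space $\Lambda=H^0(S,l\lambda)$ separates $a$-jets for some $a\ge l\mu_A\eps^d/2$. By \eqref{e-lambda} we have $h(\Lambda)\le C_1l\eps^d$, with $C_1$ independent of $A$ and $m$. So $h(\Lambda)/a\le2C_1/\mu_A$, which is at most $\eta/\eps$ once $A$ is large enough.
\end{proof}

\subsection{Extending sections from the generic fiber}
In this subsection we fix one pair $(X,B)$ and a subfield $\kappa=k(S)$ of $K$, with $\dim S=i<n$. A prime divisor of $X$ is \emph{horizontal} if its valuation is trivial on $\kappa$, and \emph{vertical} otherwise. We write $N^{\rm v}$ for the vertical part of a divisor $N$.

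\begin{defn}
Let $\VV\subset K$ be a finite dimensional $\kappa$-subspace, $N$ a vertical integral divisor on $X$, and $a\ge0$ an integer. We say that $(\VV,N)$ \emph{has order $a$} if there is a finite dimensional $k$-subspace $U\subseteq\VV$ such that
\begin{enumerate}
\item $U$ spans $\VV$ over $\kappa$;
\item $\ord_Pu\ge-\mult_PN$ for all $u\in U$ and all vertical $P$;
\item $\OO_{S,s}U=U+\fm_s^{a+1}U$ for a general closed point $s\in S$.
\end{enumerate}
\end{defn}

Condition (3) is preserved if $U$ is multiplied by any finite dimensional $k$-subspace of $K$. If $U$ satisfies (3) for $a$, then $U^j$ satisfies it for $aj$, as one checks on the graded pieces of the $\fm_s$-adic filtration.

\begin{lemma}\label{l-step}
Suppose that $(\VV,N)$ has order $a\ge i+1$. Let $\RR\subset K$ be a finite dimensional $\kappa$-subspace and $b\ge0$ an integer. Then for all large $q=p^e$,
\[
\bigl(\phi^e(\RR\VV^{q-b}),\ N+K_X^{\rm v}\bigr)
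\]
has order $a-i-1$.
\end{lemma}

\begin{proof}
Note that $\phi^e$ takes finite dimensional $\kappa$-subspaces to finite dimensional $\kappa$-subspaces. We may assume that $i>0$ and that $\VV$ and $\RR$ are nonzero. Let $U$ be as in the definition.

We first show the following. Given finitely many vertical divisors $P_j$, there is $c\ge1$ such that $\VV^c$ is spanned by elements $u$ with $\ord_Pu\ge-c\mult_PN$ for all vertical $P$, the inequality being strict for each $P_j$.

Choose $S$ normal and projective so that the subsheaf $\EE=\OO_SU$ of the constant sheaf $\VV$ is locally free. Let $\Sigma\subsetneq S$ be the union of the centers of the $P_j$, and let $s$ be a general point. Let $\psi:\PP(\EE)\to Y$ be the Stein factorization of the morphism defined by $U$. Since $a\ge1$, that morphism is unramified at every point of the fiber $\PP(\EE)_s$. So $\psi$ is an isomorphism over a neighborhood of $\psi(\PP(\EE)_s)$, and this set is disjoint from $\psi(\PP(\EE)|_\Sigma)$. By Serre vanishing on $Y$, for $c\gg0$ the global sections of $\Sym^c\EE$ that vanish along $\Sigma$ generate it at $s$. Their images in $\VV^c$ are the required elements.

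Fix a finite spanning set of $\RR$. Its elements satisfy $\ord_P\ge-k_P-b\mult_PN$ for all but finitely many vertical $P$. Apply the preceding statement to the exceptions, take a high power, and multiply by the spanning set. After enlarging $c$, we obtain a finite dimensional $k$-space $U'$ that spans $\RR\VV^c$ and satisfies
\[
\ord_P\ge-k_P-(b+c)\mult_PN\qquad\text{for all vertical }P.
\]

Put $U''=U'U^{q-b-c}$ and $\MM=\OO_{S,s}U''$. By \eqref{e-trace}, the $k$-space $\phi^e(U'')$ satisfies condition (2) for $N+K_X^{\rm v}$. For $q\gg0$, \eqref{e-frob} gives
\[
\MM=U''+\fm_s^{a(q-b-c)+1}\MM\subseteq U''+\fm_s^{(a-1)q}\MM\subseteq U''+(\fm_s^{a-i})^{[q]}\MM .
\]
Hence
\[
\phi^e(\MM)=\phi^e(U'')+\fm_s^{a-i}\phi^e(\MM).
\]
Here $\phi^e(\MM)$ is a finitely generated $\OO_{S,s}$-module that spans $\phi^e(\RR\VV^{q-b})$ over $\kappa$. By Nakayama's lemma it is generated by $\phi^e(U'')$. This gives conditions (1) and (3).
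\end{proof}

\begin{proposition}\label{p-ext}
Let $(W,\Theta)$ be an snc pair over $\kappa$ with function field $K$. Let $\deg$ denote the degree with respect to an ample divisor on $W$, and let $L_W$ be the push-forward of $L|_{X_\kappa}$. Suppose that $V$ generates $\OO_W(H)$, where $H=N_V$. Let $r,r'$ be positive integers such that $r\Theta$ is integral and
\[
M=r(K_W+\Theta)+r'H
\]
is big. Assume that
\begin{equation}\label{e-hor}
\ord_Pu\ge-l\mult_P(rL+r'N_V)
\end{equation}
for all $l\ge1$, all $u\in H^0(W,lM)$ and all horizontal $P\subset X$.

If $\Lambda\subset\kappa$ separates $a$-jets, $a\geq 1$, then for any nonzero $\sigma_0,\sigma_1\in H^0(W,M)$ the polar divisor of $\sigma_1/\sigma_0$ on $W$ satisfies
\[
\deg(\sigma_1/\sigma_0)_\infty\le n\Bigl(r+r'h(V)+rn\frac{h(\Lambda)}a\Bigr)\deg L_W .
\]
\end{proposition}

\begin{proof}
All spaces of sections below are taken on $W$. For an ample divisor $A$ put
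\[
A_\nu=A+\nu K_W+\lfloor\nu\Theta\rfloor,\qquad E_\nu=\lfloor(\nu+1)\Theta\rfloor-\lfloor\nu\Theta\rfloor\qquad(0\le\nu\le r).
\]
Each $E_\nu$ is reduced, and $A_{\nu+1}=K_W+E_\nu+A_\nu$ for $\nu<r$. Choose $A$ so ample that the $A_\nu$ are very ample and
\begin{gather}
H^0(A_r)\,V^{r'}=H^0(A+M),\label{e-mult}\\
\phi^eH^0(K_W+E_\nu+qA_\nu)=H^0(A_{\nu+1})\quad\text{for all }e\text{ and all }\nu<r.\label{e-surj}
\end{gather}
For \eqref{e-surj}, apply Fujita vanishing to the kernel of $F_*\OO(K_W+E_\nu)\to\OO(K_W+E_\nu)$, twisted by the divisors $p^jA_\nu$. Since the $A_\nu$ are very ample, there is $b$ such that
\begin{equation}\label{e-gen}
H^0(K_W+E_\nu+bA_\nu)\,H^0(A_\nu)^{q-b}=H^0(K_W+E_\nu+qA_\nu)\quad\text{for }q\ge b .
\end{equation}

Fix an integer $J\ge1$. Starting from $\VV_{0,0}=H^0(A)$, define for $j<J$ and $\nu<r$
\begin{align*}
\VV_{j,\nu+1}&=\phi^e\Bigl(H^0\bigl(K_W+E_\nu+b(A_\nu+jM)\bigr)\,\VV_{j,\nu}^{\,q-b}\Bigr),\\
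\VV_{j+1,0}&=\VV_{j,r}\,V^{r'}.
\end{align*}
At each step $e$ will be taken large enough for Lemma~\ref{l-step}. By induction, \eqref{e-trace} and \eqref{e-mult}--\eqref{e-gen} give
\begin{equation}\label{e-tower}
\sigma^jH^0(A_\nu)\subseteq\VV_{j,\nu}\subseteq H^0(A_\nu+jM)\qquad\text{for all }\sigma\in H^0(M).
\end{equation}
Indeed, the argument of $\phi^e$ contains $\sigma^{jq}H^0(K_W+E_\nu+qA_\nu)$ and is contained in $H^0(K_W+E_\nu+q(A_\nu+jM))$.

Let $U_0$ be the $k$-span of a $\kappa$-basis of $H^0(A)$, and put $l=\lceil Jrn/a\rceil$. The space $U_0\Lambda^l$ shows that $(\VV_{0,0},N_{U_0}^{\rm v}+lN_\Lambda)$ has order $Jrn$. By Lemma~\ref{l-step}, each of the $Jr$ trace steps adds $K_X^{\rm v}$ to the divisor and lowers the order by $i+1\le n$. Each multiplication by $V^{r'}$ adds $r'N_V^{\rm v}$ and keeps the order. Since $K_X\le L$, we conclude that $\VV_{J,0}$ is spanned by a $k$-space $U$ with
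\[
N_U^{\rm v}\le N_{U_0}^{\rm v}+lN_\Lambda+J(rL+r'N_V)^{\rm v}.
\]

As $M$ is big, there are $l_0$ and a nonzero $u_0\in H^0(l_0M-A)$, both independent of $J$. By \eqref{e-tower} we have $u_0U\subseteq H^0((J+l_0)M)$. So \eqref{e-hor} bounds the horizontal part of $N_U$. Together these bounds give
\[
h(U)\le J\Bigl(r+r'h(V)+rn\frac{h(\Lambda)}a\Bigr)+O(1)\qquad(J\to\infty).
\]
On the other hand, $\kappa U$ contains $\sigma_0^Ju$ and $\sigma_1^Ju$ for any nonzero $u\in H^0(A)$. Hence on $W$, by \eqref{e-siu},
\[
J\deg(\sigma_1/\sigma_0)_\infty\le\deg N_U\le n\,h(U)\deg L_W .
\]
Divide by $J$ and let $J\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-sesh}}
Suppose that the theorem fails. Then there is a sequence $(X_m,B_m)$ in characteristics $p_m>0$ with $\eps=\eps(L_m)\to0$, and either $n\le3$ or $p_m\to\infty$. Take $\kappa_m$ and $d$ from Proposition~\ref{p-fib}. By that proposition and Lemma~\ref{l-coord}, Corollary~\ref{c-model} applies with $\theta\lesssim1/\eps$. Let $W$, $D$, $H$ and $\Phi=\sum b_jD_j$ be as in the corollary.

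Fix a very ample divisor $A$ on $W$ and use it to define degrees. Since $H$ is big, there is a constant $c_1$ with $A\preceq c_1H$ and $D\preceq c_1H$. By \eqref{e-siu} and Proposition~\ref{p-fib}(3),
\begin{equation}\label{e-small}
\deg L_W\le c_1^{d-1}\,L\cdot H^{d-1}\cdot X_\kappa\lesssim\eps^{1-d}\,L^d\cdot X_\kappa\lesssim\eps .
\end{equation}

The divisor $L_W=K_W+\sum\beta_{j,m}D_j$ is big on $W_m$. So
\[
\sum(1-\beta_{j,m})\deg D_j\le\deg(K_W+D).
\]
The right hand side is independent of $m$, because $\OO(K_{W_m})$ is the specialization of the dualizing sheaf of $W$. As $\beta_{j,m}\le1$, the numbers $\beta_{j,m}$ are bounded. Put $\beta_j=\lim\beta_{j,m}$, so that $\beta_j\le b_j$. Let $N$ be the sum of those $D_j$ for which $\beta_j<b_j$.

\begin{claim}\label{c-big}
For almost all $m$, the divisor $N$ is big on $W_m$.
\end{claim}

\begin{proof}
Put $\Xi=K_W+\sum\beta_jD_j$. By \eqref{e-small} we have $\Xi\cdot A^{d-1}=0$. Suppose that $d\ge2$, and choose $c_2$ so that $c_2A\pm\Xi$ are ample. Then $|L_W\cdot\Xi\cdot A^{d-2}|\le c_2\deg L_W$. In the limit we get $\Xi^2\cdot A^{d-2}=0$.

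These equalities also hold on $W_m$ for almost all $m$, and $W_m$ is geometrically irreducible. By the Hodge index theorem, $\Xi\equiv0$ on $W_m$. Thus
\[
\sum(b_j-\beta_j)D_j\equiv K_W+\Phi\ge L_W
\]
is big on $W_m$.
\end{proof}

Fix a rational number $\tau>0$ smaller than all the positive differences $b_j-\beta_j$. For almost all $m$ we have
\[
K_W+\Phi\ge L_W+\tau N .
\]
Let $\eta>0$ be rational. Choose rational numbers $0<t_0<t<1$ with $(1-t_0)c_1\le\eta$, and a $\Q$-divisor $\Theta$ with $t_0\Phi\le\Theta\le t\Phi$. Then
\[
K_W+\Theta+\eta H-\tau N\ge L_W+\bigl(\eta H-(1-t_0)D\bigr)
\]
is big on $W_m$ for almost all $m$.

By Claim~\ref{c-big}, there is a nonconstant function $g$ on $W_m$ with poles only along $N$. Let $\nu$ be its largest pole order, so that $\deg(g)_\infty\ge\nu$. For sufficiently divisible $r$, which may depend on $m$, choose
\[
0\ne\sigma_0\in H^0\bigl(W_m,r(K_W+\Theta+\eta H-\tau N)\bigr),\qquad\sigma_1=\sigma_0\,g^{r\tau/\nu}.
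\]
Both are sections of $r(K_W+\Theta)+r\eta H$, and $\deg(\sigma_1/\sigma_0)_\infty\ge r\tau$.

Apply Proposition~\ref{p-ext} with $r'=r\eta$ and with $\Lambda$ from Proposition~\ref{p-fib}(4). Hypothesis \eqref{e-hor} holds by Corollary~\ref{c-model}(3). Dividing by $r$ and using \eqref{e-small}, we get
\[
\tau\le n\Bigl(1+\frac{c\eta}\eps+\frac{n\eta}\eps\Bigr)\deg L_W\le C(\eps+\eta)
\]
for almost all $m$. Neither $\tau$ nor $C$ depends on $m$ or on $\eta$. Since $\eps\to0$ and $\eta$ is arbitrary, this is a contradiction. The bound on the volume follows from \eqref{e-sesh}.\qed

\subsection{Proof of Theorems~\ref{t-main} and \ref{t-dcc}}
Call a sequence of $n$-dimensional slc models $(X_m,B_m)$ with coefficients in $\CC$ \emph{admissible} if the base fields $k_m$ are uncountable of characteristic $p_m>0$, and either $p_m\to\infty$, or $n=3$ and all $p_m>5$. Theorem~\ref{t-sesh} then applies over almost all $k_m$. Theorems~\ref{t-lcm} and \ref{t-glue} apply over their ultraproduct $k^*$, which is algebraically closed.

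\begin{proposition}\label{p-limit}
Let $(X_m,B_m)$ be an admissible sequence whose volumes $v_m$ are bounded, and let $v_\infty=\lim v_m$.
\begin{enumerate}
\item We have $v_m\le v_\infty$ for almost all $m$.
\item If $v_m=v_\infty$ for almost all $m$, then almost all the pairs $(X_m,B_m)$ are specializations of a single slc model over $k^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume first that the $(X_m,B_m)$ are lc models. By Theorem~\ref{t-sesh}, we can apply Lemma~\ref{l-coord} with $\eps$ independent of $m$. So Corollary~\ref{c-model} applies with $\kappa_m=k_m$. It gives $(W,\Phi)$ over $k^*$ such that, for each $0\le t<1$ and almost all $m$,
\begin{equation}\label{e-sandwich}
\vol(K_{W_m}+t\Phi_m)\le v_m\le\vol(K_{W_m}+\Phi_m).
\end{equation}

Let $(W,\Psi)$ be any snc pair with $K_W+\Psi$ big. Specializing the conclusion of Theorem~\ref{t-lcm} shows that
\begin{equation}\label{e-volsp}
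\vol(K_{W_m}+\Psi_m)=\vol(K_W+\Psi)\qquad\text{for almost all }m.
\end{equation}
Let $A$ be very ample on $W$, and consider the $s\ge0$ for which $K_W+\Phi+sA$ is big. By Bertini's theorem, \eqref{e-sandwich} and \eqref{e-volsp}, the volume of this divisor is at least $v_\infty$. By Theorem~\ref{t-sesh} we have $v_\infty>0$. Since the volume is continuous, the set of such $s$ is both open and closed in $[0,\infty)$. It is nonempty, so $K_W+\Phi$ is big.

Now \eqref{e-volsp} applies to $t\Phi$ for $t\leq 1$ close to $1$. Letting $t\to1$ in \eqref{e-sandwich} gives $v_\infty=\vol(K_W+\Phi)$, and (1) follows.

Suppose that $v_m=v_\infty$. Let $(Y,\Phi_Y)$ be the log canonical model of $(W,\Phi)$. On a common normal model of $X_m$, $W_m$ and $Y_m$, the negativity lemma and Corollary~\ref{c-model}(2) give
\[
L\le\rho^*L_W\le\rho^*(K_W+\Phi)=\psi^*(K_Y+\Phi_Y)+E .
\]
As $L$ is nef and $E$ is $\psi$-exceptional, the negativity lemma then gives $L\le\psi^*(K_Y+\Phi_Y)$. Both sides have volume $v_\infty$. Subtracting a nonzero effective $\R$-divisor from a nef and big one strictly lowers the volume \cite[Theorem A]{FKL16}. So the two sides are equal. They are pull-backs of ample divisors from $X_m$ and from $Y_m$, and hence $(X_m,B_m)=(Y_m,\Phi_{Y,m})$. In particular $\Phi_Y$ is a $\Q$-divisor. This proves (2) for lc models.

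In general, the normalization $(\bar X_m,\bar D_m+\bar B_m)$ is a disjoint union of lc models whose volumes add up to $v_m$. By Theorem~\ref{t-sesh} the number of components is bounded, so it is constant for almost all $m$. Applying (1) to each component proves (1) for $X_m$.

If $v_m=v_\infty$ for almost all $m$, then equality holds for each component. So the normalizations are specializations of a disjoint union of lc models $(\bar X,\bar D+\bar B)$ over $k^*$. The formation of $\bar D^\nu$ and of the different commutes with almost all specializations.

The involution $\tau_m$ of $\bar D_m^\nu$ preserves the ample class $K_{\bar D^\nu}+\operatorname{Diff}\bar B$. So its graph has bounded degree in a fixed embedding of $\bar D^\nu\times\bar D^\nu$. These graphs are therefore specializations of one subscheme over $k^*$. By constructibility, it is the graph of a generically fixed point free involution $\tau$ preserving the different. Theorem~\ref{t-glue} gives an slc model $(X,B)$ over $k^*$. Almost all of its specializations are demi-normal, with normalization data $(\bar X_m,\bar D_m+\bar B_m,\tau_m)$. They are thus isomorphic to $(X_m,B_m)$.
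\end{proof}

For $\epsilon$-lc pairs, Remark~\ref{r-elc} shows that this proof uses only the klt case of Theorem~\ref{t-lcm}. This justifies the assertion about them in Remark~\ref{r-inputs}.

Extending the algebraically closed base field affects neither the hypotheses nor the conclusions of Theorems~\ref{t-main} and \ref{t-dcc}. We may therefore assume that all base fields are uncountable.

\begin{proof}[Proof of Theorem~\ref{t-dcc}]
In characteristic zero the volumes form a DCC set, by \cite[Theorem 1.3]{HMX14} applied to the normalizations and the Lefschetz principle. So if either assertion failed, there would be an admissible sequence with strictly decreasing volumes. This contradicts Proposition~\ref{p-limit}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
By \cite[Theorem 1.1]{HMX18} and the Lefschetz principle, one integer $r$ works for all fields of characteristic zero. So if the theorem fails, there is an admissible sequence of volume $v$ such that $m!(K_{X_m}+B_m)$ is not a very ample Cartier divisor for any $m$.

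By Proposition~\ref{p-limit}(2), almost all of these pairs are specializations of one slc model $(X,B)$. Choose $r$ such that $r(K_X+B)$ is very ample. Then $r(K_{X_m}+B_m)$ is very ample for almost all $m$, and in particular for some $m\ge r$. Since $r$ divides $m!$, this is a contradiction.
\end{proof}

\subsection{Proof of Corollary~\ref{c-lift}}
Suppose that there are counterexamples $(X_m,B_m)$ over fields $k_m$ with $p_m\to\infty$. After passing to uncountable extensions $k'_m$, Proposition~\ref{p-limit}(2) shows that almost all of them are specializations of one slc model in characteristic zero. Spread it out to a flat projective family of slc models over a finitely generated ring $R$. After localizing, we may assume that $R$ is smooth over $\Z$.

The points of $\Spec(R\otimes k_m)$ whose geometric fiber is isomorphic to a base change of $(X_m,B_m)$ form a constructible set. For almost all $m$ this set has a $k'_m$-point, and hence a $k_m$-point. By smoothness, the corresponding homomorphism $R\to k_m$ lifts to the Witt vectors of $k_m$. Pulling back the family gives a lifting of $(X_m,B_m)$, which is a contradiction.\qed

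\end{document}
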